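\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cs}{\mathbin{\#}}
\DeclareMathOperator{\CS}{cs}
\DeclareMathOperator{\KS}{ks}

\title{Definite stabilization of smooth $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the copies of $S^2\times S^2$ in Wall's stabilization theorem can be replaced by a negative definite $4$-manifold with boundary. The smooth Whitney trick and the $5$-dimensional $s$-cobordism theorem hold, for every fundamental group, after blowing up and adding $(-1)$-traces of genus one two-bridge knots. As an application, we prove that compact oriented smooth $4$-manifolds are homeomorphic after blow-ups if and only if they are diffeomorphic after such a stabilization. Further, we show that $s$-cobordisms are also trivialized by copies of a single manifold with zero intersection form, the $0$-trace of the Borromean rings.
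\end{abstract}
\maketitle

\section{Introduction}

A stabilization of a smooth $4$-manifold is its connected sum with $S^2\times S^2$. Wall \cite{Wall} proved that $h$-cobordant closed simply connected $4$-manifolds become diffeomorphic after finitely many stabilizations. The added spheres can be used to embed Whitney disks, and this gives the stable $s$-cobordism theorem of Lawson \cite{Law} and Quinn \cite{Qui}. Gompf \cite{Gom} showed that any two homeomorphic compact oriented smooth $4$-manifolds are stably diffeomorphic. Without stabilization all of these statements are false, by the work of Donaldson \cite{Don}.

A stabilization increases both $b^+$ and $b^-$. For summands that increase only one of them, the known results point in the opposite direction. Friedman--Morgan \cite{FM} found homeomorphic complex surfaces that remain non-diffeomorphic after any number of blow-ups. Alfieri--Dai--Mallick--Taniguchi \cite[Theorem~1.2, Corollary~1.4]{ADMT} constructed a cork whose involution extends over no negative definite filling with $H_1(\,\cdot\,;\Z/2)=0$, and a cork that survives the sum with $n\CP$ and with $n\CPb$ for all $n$. Yasui \cite[Theorem~1.11]{Yas} constructed exotic $4$-manifolds that survive the boundary sum with every Stein domain whose intersection form is nondegenerate.

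These results leave open whether indefiniteness is what makes stabilization work. Is there an exotic pair which survives the connected sum with \emph{every} definite $4$-manifold, when the summand is allowed to have boundary? We do not know of a problem list that records this question. The purpose of this paper is to show that there is no such pair of oriented manifolds, and that an explicit family of definite summands suffices.

To be specific, for $N\geq 1$ let $J_N$ be the genus one two-bridge knot of Definition~\ref{def:T}; the knot $J_1$ is the right-handed trefoil. Let $T_N$ be the $(-1)$-trace of the mirror image of $J_N$, and set
\[
T(N,k,m)=k\,T_N\cs m\,\CPb .
\]
This manifold is simply connected, its intersection form is $\langle -1\rangle^{k+m}$, and its boundary consists of $k$ homology spheres. Our main result is the following (Theorem~\ref{thm:main} in Section~\ref{sec:main}).

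\begin{theorem*}
For compact, connected, oriented smooth $4$-manifolds $X$ and $X'$ the following conditions are equivalent.
\begin{enumerate}
\item The manifolds $X\cs m\CPb$ and $X'\cs m\CPb$ are homeomorphic for some $m$.
\item For some $T=T(N,k,m)$ there is a diffeomorphism $X\cs T\to X'\cs T$ which is the identity on $\partial T$.
\end{enumerate}
\end{theorem*}

Here the maps preserve orientation. In particular, every cork twist extends smoothly after a definite stabilization. The theorem also describes the relation of homeomorphism up to blow-ups in purely smooth terms.

The proof rests on a smooth Whitney trick in $M\cs T(N,k,m)$, given in Theorem~\ref{thm:whitney}. It makes no assumption on $\pi_1(M)$. By comparison, the unstabilized topological theory \cite{FQ} needs such an assumption, and its failure for free groups has recently been announced \cite{OAI}. Blow-ups produce embedded Whitney disks, at the price of negative framings. The new point is that the framings can be raised again without adding any positive homology class. After further blow-ups, a Clifford torus dual to a Whitney disk lies in a copy of the $0$-trace of $J_N$. Adding $T_N$ then creates an embedded sphere of square $-1$ that meets the disk once. We show in Theorem~\ref{thm:size} that neither $N$ nor $k$ can be bounded in this Whitney trick.

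In Section~\ref{sec:borromean} we give a companion result in which the summand is fixed and no blow-ups are used. Let $Q$ be the $0$-trace of the Borromean rings, a spin manifold with $b^+=b^-=0$. The next statement combines Theorems~\ref{thm:scob} and~\ref{thm:scobQ}.

\begin{theorem*}
Every compact oriented smooth $5$-dimensional $s$-cobordism becomes a product after summing along an arc with $T\times I$, where $T$ may be chosen either of the form $T(N,k,m)$ or of the form $kQ$.
\end{theorem*}

\begin{remark}
The closest earlier results using summands other than $S^2$-bundles are those of Freedman--Taylor \cite{FT}, who remove smoothing obstructions by end sum with a universal exotic $\mathbb R^4$ containing solutions to link slice problems. They build on Casson's reduction \cite{Cas} of the simply connected $h$-cobordism theorem to such problems. Section~\ref{sec:borromean} is in the spirit of that work. The summands of Section~\ref{sec:main} are of a different kind, being compact and definite. Our results do not decide whether one copy of $S^2\times S^2$ suffices for closed simply connected $4$-manifolds.
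\end{remark}

\subsection*{Acknowledgments}
We owe the use of finger moves to Casson \cite{Cas}, tubing into dual surfaces to Norman \cite{Nor}, and the use of Clifford tori and their caps to Freedman--Quinn \cite{FQ}.

\section{Background and definitions}\label{sec:background}

Manifolds are smooth unless they are called topological. They are compact and oriented, and $4$-manifolds and cobordisms are connected. Homeomorphisms and diffeomorphisms of $4$-manifolds preserve orientation. Connected sums are formed in the interior, and $kX$ is the sum of $k$ copies of $X$. The \emph{$n$-trace} of a knot is obtained from $B^4$ by attaching an $n$-framed $2$-handle along the knot.

Immersed surfaces are proper, and their only singularities are transverse double points. For a connected immersed surface $W$ with framed boundary, $e(W)$ denotes the Euler number of its normal bundle relative to this framing. We call $W$ \emph{framed} if $e(W)=0$. If $W$ is embedded, $e(W)$ is its self-intersection number. We use the following standard operations; see \cite[Chapter~1]{FQ} and \cite[Section~2.2]{GS}.
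\begin{itemize}
\item[-] Blowing up at a double point, of either sign, removes that double point. Blowing up at any other point of $W$ lowers $e(W)$ by one. In both cases $W$ is replaced by its proper transform, and the complement of the old surface embeds in the complement of the new one.
\item[-] Adding a local kink creates one double point, of either prescribed sign, and changes $e(W)$ by $\mp 2$ accordingly.
\item[-] Euler numbers add when two surfaces are tubed together.
\end{itemize}

For an immersed surface $F\subset M$, let $K(F)$ be the kernel of the surjection $\pi_1(M\setminus F)\to\pi_1(M)$. It is normally generated by finitely many meridians, one for each component of the source of $F$. The surface is \emph{$\pi_1$-negligible} if $K(F)$ is trivial. We first recall Casson's way of arranging this.

\begin{lemma}[\cite{Cas}]\label{lem:casson}
Let $F'$ and $F''$ be unions of components of $F$, possibly equal. Let $K'$ and $K''$ be the normal closures of their meridians in $\pi_1(M\setminus F)$. If $K(F)=[K',K'']$, then $F$ can be made $\pi_1$-negligible by finitely many finger moves of $F''$ into $F'$.
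\end{lemma}

\begin{proof}
The group $[K',K'']$ is normally generated by the commutators $[\mu',g\mu''g^{-1}]$, where $\mu',\mu''$ are meridians of $F',F''$ and $g\in\pi_1(M\setminus F)$. Since $K(F)$ is finitely normally generated, finitely many of these commutators suffice. A finger move along an arc representing $g$ replaces the group of the complement by its quotient by the corresponding commutator. Perform these moves along disjoint arcs.
\end{proof}

It is convenient to state the search for Whitney disks in the exterior of the surface.

\begin{definition}\label{def:problem}
A \emph{Whitney problem} $(E,\gamma)$ consists of a $4$-manifold $E$ and a framed link $\gamma=\gamma_1\cup\dots\cup\gamma_r$ in $\partial E$, subject to two conditions.
\begin{itemize}
\item[-] Each $\gamma_i$ is null-homotopic in $E$.
\item[-] There are disjoint embedded tori $\Theta_1,\dots,\Theta_r\subset\partial E$ such that $\pi_1(\Theta_i)\to\pi_1(E)$ is trivial and $\Theta_i$ meets $\gamma$ transversely in a single point, which lies on $\gamma_i$.
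\end{itemize}
A \emph{solution in $E\cs T$} is a collection of disjoint embedded framed disks in $E\cs T$ with boundary $\gamma$.
\end{definition}

Suppose that $F\subset M$ is $\pi_1$-negligible, and that $c_1,\dots,c_r$ are disjoint Whitney circles on $F$. Thus $c_i$ consists of two arcs in $F$ joining a pair of double points of opposite signs, and it changes sheets at these two points. Assume that each $c_i$ is null-homotopic in $M$. Choose a collar for a prospective Whitney disk along each $c_i$, standard near the two corners. Let $E$ be the exterior of a thin regular neighborhood of $F$. The collars meet $\partial E$ in a link $\gamma$, which inherits the Whitney framing \cite[Section~1.4]{FQ}.

The pair $(E,\gamma)$ is a Whitney problem. Indeed, $\pi_1(E)\cong\pi_1(M)$, so $\gamma_i$ is null-homotopic in $E$. Near one of the two double points on $c_i$, take complex coordinates in which $F=\{zw=0\}$, the neighborhood is $\{|zw|\leq\varepsilon^2\}$, and the collar lies in the quadrant where $z$ and $w$ are real and nonnegative. The Clifford torus
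\[
\Theta_i=\{|z|=|w|=\varepsilon\}\subset\partial E
\]
meets $\gamma$ only at $(\varepsilon,\varepsilon)$. Its fundamental group is generated by two meridians of $F$, and these are null-homotopic in $E$. A solution in $E\cs T$, together with the collars, gives disjoint embedded framed Whitney disks in $M\cs T$ whose interiors miss $F$.

Next we define the summands. Let $\Theta=S^1\times S^1$, with the curves $a=S^1\times\{1\}$ and $b=\{1\}\times S^1$ and the point $x=(-1,-1)$. The circles $a\times\{1\}$ and $b\times\{-1\}$ are disjoint in $\Theta\times\partial D^2$, and they have product framings given by parallel curves in $\Theta$.

\begin{definition}\label{def:T}
Let $C_N$ be obtained from $\Theta\times D^2$ by attaching $2$-handles along $a\times\{1\}$ and $b\times\{-1\}$, each with framing $-N$ relative to the product framing. Let $\Delta=\{x\}\times D^2$.

The manifold $\Theta\times D^2$ has one $0$-handle, two $1$-handles, and one $2$-handle with cocore $\Delta$. The two added handles cancel the $1$-handles, and $H_2(C_N)$ is generated by the torus $\Theta\times\{0\}$ of square zero. Hence $C_N$ is the $0$-trace of a knot $J_N$, and $\Delta$ is the cocore of its $2$-handle. We define $T_N$ to be the $(-1)$-trace of the mirror image of $J_N$.
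\end{definition}

\begin{remark}\label{rem:J}
The standard Kirby diagram of $\Theta\times D^2$ is the Borromean rings with two dotted components and one $0$-framed component \cite{GS}. The cancellation puts $N$ full twists into each of the two bands of a genus one Seifert surface for the third component. So $J_N$ is a double twist knot, and in particular an alternating knot of genus one. The manifold $C_1$ is the cusp neighborhood, $J_1$ is the right-handed trefoil, and $\partial T_1$ is the Poincar\'e homology sphere.
\end{remark}

\section{The Whitney trick after definite stabilization}\label{sec:main}

In Section~\ref{subsec:whitney} we solve every Whitney problem after summing with some $T(N,k,m)$. We deduce the $s$-cobordism theorem in Section~\ref{subsec:scob} and apply it to exotic $4$-manifolds in Section~\ref{subsec:exotic}. Lower bounds on the size of the summand are given in Section~\ref{subsec:size}.

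\subsection{Finding Whitney disks}\label{subsec:whitney}
The following observation is the only place where $T_N$ enters the construction.

\begin{lemma}\label{lem:raise}
There is an embedded disk $\Delta'\subset C_N\cs T_N$ which agrees with $\Delta$ near its boundary and has $e(\Delta')=1$ relative to the boundary framing induced by $\Delta$.
\end{lemma}

\begin{proof}
Each of $C_N$ and $T_N$ is a $4$-ball with one $2$-handle. Form the connected sum by deleting a smaller concentric ball from each $4$-ball and identifying the two resulting $3$-spheres by a reflection. The attaching knots are mirror images, so we may choose the reflection to match them. The cores of the two handles, extended radially to the identified spheres, then form a smoothly embedded $2$-sphere $S$.

The class of $S$ is a sum of generators of $H_2(C_N)$ and $H_2(T_N)$, so $S\cdot S=0+(-1)=-1$. The sphere meets the cocore $\Delta$ transversely in one point. Orient $S$ so that this intersection is positive, and let $\Delta'$ be the oriented resolution of $\Delta\cup S$. It is an embedded disk, being the connected sum of $\Delta$ and $S$, and
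\[
e(\Delta')=e(\Delta)+2\,\Delta\cdot S+S\cdot S=0+2-1=1.\qedhere
\]
\end{proof}

To use this, we must find many disjoint copies of $(C_N,\Delta)$ along a given disk.

\begin{lemma}\label{lem:solve}
Let $(E,\gamma)$ be a Whitney problem. There is an integer $k\geq0$ such that, for every sufficiently large $N$, the problem has a solution in $E\cs T(N,k,m)$ for some $m$.
\end{lemma}

\begin{proof}
Fix a collar $\partial E\times[0,1]$ of $\partial E=\partial E\times\{0\}$. Choose immersed disks $W=W_1\cup\dots\cup W_r$ bounded by $\gamma$ which meet the collar in $\gamma\times[0,1]$. The proof has four steps.

\smallskip
\emph{Step 1: making $W$ $\pi_1$-negligible.}
The torus $\Theta_i\times\{1\}$ meets $W$ in one point. Puncturing it there shows that a meridian of $W_i$ is a commutator of two loops in $E\setminus W$. Both loops are null-homotopic in $E$, so they lie in $K(W)$. Therefore $K(W)=[K(W),K(W)]$. By Lemma~\ref{lem:casson}, after finger moves outside the collar we may assume that $W$ is $\pi_1$-negligible. Every loop in $\Theta_i\times\{1\}$ that misses $W$ is now null-homotopic in the complement of $W$ and of $\partial E\times[0,1)$.

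\smallskip
\emph{Step 2: embedding $W$.}
Blow up all double points of $W$. If necessary, blow up further points of $W$ outside the collar, so that
\[
e(W_i)=-n_i\leq 0\qquad\text{for all } i.
\]
The disks $W_i$ are now embedded and pairwise disjoint in a blow-up $E_1$ of $E$. The null-homotopies from Step 1 avoid the points that were blown up, so they persist in $E_1\setminus W$. Set $k=n_1+\dots+n_r$.

\smallskip
\emph{Step 3: finding $k$ copies of $C_N$.}
Identify $\Theta_i$ with $\Theta$ so that $\Theta_i\cap\gamma$ is the point $x$. Choose disjoint bicollars $\Theta_i\times[-1,1]\subset\partial E$ which meet $\gamma$ in $\{x\}\times[-1,1]$. Let $R=[-1,1]\times[0,1]$. The region $\Theta_i\times R$ of the collar meets $W$ in $\{x\}\times R\subset W_i$. Choose $n_i$ disjoint disks in the interior of $R$, and take their products with $\Theta_i$. In total this gives $k$ disjoint copies of $\Theta\times D^2$ in the interior of $E_1$, which we parametrize so as to preserve orientation. Each copy meets $W$ exactly in its fiber $\Delta$.

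Let $E^\circ$ be the complement in $E_1$ of $W$ and of the interiors of these $k$ copies. We claim that the circles $a\times\{1\}$ and $b\times\{-1\}$ on the boundary of each copy are null-homotopic in $E^\circ$. Any point on the boundary of one of the chosen disks can be joined to the edge $[-1,1]\times\{1\}$ of $R$ by a path that avoids the interiors of all the disks. The curves $a$ and $b$ miss $x$. So the product of such a path with $a$ or $b$ is a homotopy in $E^\circ$ to a loop outside $\partial E\times[0,1)$. That loop is null-homotopic in $E^\circ$ by Steps 1 and 2, proving the claim.

Choose immersed disks in $E^\circ$ bounded by these $2k$ circles, and call them caps. Blow up all double points of the union of the caps. The caps become disjoint and embedded, with Euler numbers $f_1,\dots,f_{2k}$ relative to the product framings. Let $N\geq1$ be any integer with $N\geq -f_j$ for all $j$, and blow up $N+f_j$ further points on the $j$th cap. Every cap now has Euler number $-N$, and $W$ has not changed. A tubular neighborhood of a cap is a $2$-handle attached to a copy of $\Theta\times D^2$ with framing $-N$. We have therefore found $k$ disjoint copies of $C_N$. Each meets $W$ exactly in its disk $\Delta$, and $n_i$ of these disks lie in $W_i$.

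\smallskip
\emph{Step 4: correcting the framings.}
Take the connected sum with $T_N$ inside each copy of $C_N$, and replace $\Delta$ by the disk $\Delta'$ of Lemma~\ref{lem:raise}. The $W_i$ remain disjoint embedded disks, and now
\[
e(W_i)=-n_i+n_i=0.
\]
The ambient manifold was obtained from $E$ by blow-ups and $k$ connected sums with $T_N$, all at interior points. It is therefore diffeomorphic to $E\cs T(N,k,m)$, relative to $\partial E$, where $m$ is the total number of blow-ups.
\end{proof}

Applying Lemma~\ref{lem:solve} to the exterior of a surface, as in Section~\ref{sec:background}, gives our version of the Whitney trick.

\begin{theorem}\label{thm:whitney}
Let $F$ be a $\pi_1$-negligible immersed surface in a $4$-manifold $M$. Let $c_1,\dots,c_r$ be disjoint Whitney circles on $F$ which are null-homotopic in $M$. Then for some $N,k,m$ they bound disjoint, smoothly embedded, framed Whitney disks in $M\cs T(N,k,m)$ whose interiors miss $F$. The connected sum is formed in the complement of $F$.
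\end{theorem}

\begin{corollary}\label{cor:sphere}
Let $X$ be simply connected, and let $\alpha\in H_2(X)$ satisfy $\alpha\cdot\beta=1$ for some $\beta\in H_2(X)$. Then $\alpha$ is represented by a smoothly embedded sphere in $X\cs T(N,k,m)$ for some $N,k,m$.
\end{corollary}

\begin{proof}
Represent $\alpha$ by an immersed sphere $F$, and add kinks so that the signs of its double points sum to zero. The class $\beta$ shows that a meridian of $F$ is null-homologous in $X\setminus F$. Hence $K(F)=\pi_1(X\setminus F)$ is perfect, and Lemma~\ref{lem:casson} makes $F$ $\pi_1$-negligible. The finger moves add double points in pairs of opposite signs. Pair all double points by disjoint Whitney circles, apply Theorem~\ref{thm:whitney}, and perform the Whitney moves.
\end{proof}

\subsection{Cancelling handles}\label{subsec:scob}
Let $Z$ be a $5$-dimensional $s$-cobordism from $X$ to $X'$, with fundamental group $\pi$. If $\partial X$ is nonempty, $Z$ comes with a product structure $\partial X\times I$ on its side boundary. Given a tube $D^4\times I\subset Z$ running from $X$ to $X'$ and a $4$-manifold $T$, let $Z\cs_I T$ be the result of replacing the tube with $(T\setminus\operatorname{int}D^4)\times I$. This is a cobordism from $X\cs T$ to $X'\cs T$.

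We recall the part of the proof of the $s$-cobordism theorem that works in dimension five; see \cite[Section~7.1]{FQ}. The cobordism $Z$ has a handle decomposition relative to $X$ with only $2$- and $3$-handles. Let $M$ be the level between them. It contains the belt spheres $A=\bigcup A_i$ of the $2$-handles and the attaching spheres $A'=\bigcup A'_j$ of the $3$-handles. Each family is embedded with trivial normal bundle, and $\pi_1(M)\cong\pi$. Since the torsion vanishes, the decomposition can be chosen so that the equivariant intersection numbers are
\begin{equation}\label{eq:lambda}
\lambda(A_i,A'_j)=\delta_{ij}\in\Z[\pi].
\end{equation}
The next lemma is also standard. We include the argument, since both of our $s$-cobordism theorems use it.

\begin{lemma}\label{lem:middle}
After an isotopy of $A'$, the surface $F=A\cup A'$ is $\pi_1$-negligible. Moreover, all of its double points, except for one in each $A_i\cap A'_i$, are paired by disjoint Whitney circles which are null-homotopic in $M$.
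\end{lemma}

\begin{proof}
The complement of $A$ in $M$ is diffeomorphic to the complement of a link of circles in $X$. So $A$ is $\pi_1$-negligible, and by symmetry so is $A'$. Let $K'$ and $K''$ be the normal closures in $\pi_1(M\setminus F)$ of the meridians of $A$ and of $A'$. The quotient by $K'$ is $\pi_1(M\setminus A')\cong\pi$, so $K'=K(F)$. Likewise $K''=K(F)$.

The group $K(F)$ is the fundamental group of the complement of the preimage of $F$ in the universal cover of $M$. Since $K(F)=K'$, its abelianization is generated by the meridians of the lifts of the $A_i$. Fix such a lift $\widetilde A_i$. A parallel copy of $A_i'$ is disjoint from $A'$. By \eqref{eq:lambda}, one of its lifts has intersection number one with $\widetilde A_i$, and zero with every other lift of a component of $A$. Puncturing this sphere shows that the meridian of $\widetilde A_i$ is null-homologous. Thus $K(F)$ is perfect, and $K(F)=[K',K'']$. By Lemma~\ref{lem:casson}, finger moves of $A'$ into $A$ make $F$ $\pi_1$-negligible. These moves are isotopies of $A'$.

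By \eqref{eq:lambda}, the surplus points of $A_i\cap A'_j$ fall into pairs with opposite signs and equal group elements. On each sphere, join the paired points by disjoint arcs that avoid the other double points. The resulting Whitney circles are null-homotopic because the group elements agree.
\end{proof}

\begin{theorem}\label{thm:scob}
Let $Z$ be a smooth $5$-dimensional $s$-cobordism from $X$ to $X'$. For a suitable tube and some $T=T(N,k,m)$, the cobordism $Z\cs_I T$ is diffeomorphic to $(X\cs T)\times I$, relative to $X\cs T$ and to the side boundary.
\end{theorem}

\begin{proof}
Arrange the spheres as in Lemma~\ref{lem:middle}. Take the tube swept out by the gradient flow from a small ball in $M\setminus F$. Then $Z\cs_I T$ has the same handles as $Z$, and its middle level is $M\cs T$. Choose $T$ and Whitney disks as in Theorem~\ref{thm:whitney}. The Whitney moves give an isotopy of $A'$ in $M\cs T$, after which $A_i$ and $A'_j$ meet in one point if $i=j$ and are disjoint otherwise. All the handles now cancel.
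\end{proof}

\begin{remark}
Reversing orientations gives the same results with positive definite summands. One may also arrange that $\partial T$ is connected. To do so, delete from $T$ arcs joining its boundary components; by general position these arcs miss the Whitney disks.
\end{remark}

\subsection{Application to exotic $4$-manifolds}\label{subsec:exotic}
To pass from homeomorphisms to smooth $s$-cobordisms we need some smoothing theory. Let $h\colon X\to X'$ be a homeomorphism. After an isotopy, $h$ is a diffeomorphism near $\partial X$ and on some ball in the interior \cite[Section~8.1]{FQ}. The Kirby--Siebenmann obstruction of its mapping cylinder, relative to the boundary, is the \emph{Casson--Sullivan invariant}
\[
\CS(h)\in H^3(X,\partial X;\Z/2)\cong H_1(X;\Z/2).
\]
We use three of its properties; see \cite[Essay~IV]{KS} and \cite[Section~2]{Gal}.
\begin{itemize}
\item[-] If $\CS(h)=0$, the smooth structure near the boundary of the mapping cylinder extends over the interior. The result is a smooth $s$-cobordism, by the topological invariance of Whitehead torsion \cite{Cha}.
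\item[-] For a self-homeomorphism $\sigma$ of $X$, we have $\CS(h\circ\sigma)=\CS(\sigma)+\sigma^*\CS(h)$.
\item[-] If $\sigma$ is supported in a codimension zero submanifold $Y$, then $\CS(\sigma)$ is the image of $\CS(\sigma|_Y)$ under $H_1(Y;\Z/2)\to H_1(X;\Z/2)$.
\end{itemize}
We also use Freedman's classification \cite{Fre,FQ}: closed simply connected topological $4$-manifolds with a given odd intersection form are classified by the Kirby--Siebenmann invariant $\KS\in\Z/2$, and both values occur.

Galvin \cite[Theorem~1.1]{Gal} showed that the Casson--Sullivan invariant can be changed arbitrarily after adding one copy of $S^2\times S^2$. We need to cancel it using blow-ups instead.

\begin{lemma}\label{lem:cs}
There is a homeomorphism $X\cs2\CPb\to X'\cs2\CPb$ which agrees with $h$ near the boundary and has trivial Casson--Sullivan invariant.
\end{lemma}

\begin{proof}
Let $Y=(S^1\times B^3)\cs2\CPb$. We first construct a homeomorphism $\sigma$ of $Y$, equal to the identity near $\partial Y$, with $\CS(\sigma)\neq0$.

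Let $P$ be the closed simply connected topological manifold with form $\langle-1\rangle$ and $\KS(P)=1$. Then $P\cs P$ is homeomorphic to $2\CPb$. So we may identify $Y$ topologically with $(S^1\times B^3)\cs P\cs P$. Write $S^1=\mathbb R/\Z$, and form the two sums in small balls $D_1,D_2$ centered at $(0,y_1),(0,y_2)$, where $y_1\neq y_2$. Choose a smooth function $\varphi\colon B^3\to[0,1]$ which equals $1$ near the projection of $D_1$, and equals $0$ near the projection of $D_2$ and near $\partial B^3$. The diffeomorphism
\[
\sigma_0(u,y)=(u+\varphi(y),\,y)
\]
of $S^1\times B^3$ is the identity near $D_1$, $D_2$ and the boundary. Extending it by the identity on the two copies of $P$ defines $\sigma$.

Suppose that $\CS(\sigma)=0$. Extend $\varphi$ by zero to $S^3$, and extend $\sigma$ by the identity to $(S^1\times S^3)\cs P\cs P$. The mapping torus $V$ of this extension is then smoothable, so $\KS(V)=0$. The formula
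\[
(t,u,y)\longmapsto(t,\,u+t\varphi(y),\,y)
\]
identifies the mapping torus of $\sigma_0$ with $S^1\times S^1\times S^3$. Hence $V$ is obtained from $S^1\times S^1\times S^3$ by replacing tubular neighborhoods of the circles $\{(t,t,y_1)\}$ and $\{(t,0,y_2)\}$ with copies of $S^1\times(P\setminus\operatorname{int}D^4)$. The hypersurface $S^1\times\{1/2\}\times S^3$ misses the second circle and crosses the first one transversely in one point. After an isotopy it misses the second neighborhood and meets the first one in a fiber. It thus gives a bicollared copy of $(S^1\times S^3)\cs P$ in $V$. The class $\KS(V)$ restricts to the Kirby--Siebenmann invariant of this submanifold, which is nonzero. This contradiction shows that $\CS(\sigma)$ generates $H_1(Y;\Z/2)=\Z/2$.

Now let $h_1=h\cs\mathrm{id}\colon X\cs2\CPb\to X'\cs2\CPb$. Represent $\CS(h_1)$ by an embedded circle in $X$, with a tubular neighborhood that contains the ball used for the connected sum. This gives an embedding $Y\subset X\cs2\CPb$. Extend $\sigma$ by the identity. It acts trivially on first homology, since every loop can be homotoped off $Y$. Therefore
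\[
\CS(h_1\circ\sigma)=\CS(\sigma)+\CS(h_1)=0.\qedhere
\]
\end{proof}

We can now prove the first theorem of the introduction, with control on the boundary.

\begin{theorem}\label{thm:main}
Let $X$ and $X'$ be smooth $4$-manifolds.
\begin{enumerate}
\item Let $h\colon X\cs m_0\CPb\to X'\cs m_0\CPb$ be a homeomorphism which is a diffeomorphism near the boundary. Then for some $T=T(N,k,m)$ there is a diffeomorphism $X\cs T\to X'\cs T$ which equals $h$ on $\partial X$ and the identity on $\partial T$.
\item Conversely, suppose that for some $T=T(N,k,m)$ there is a diffeomorphism $X\cs T\to X'\cs T$ which is the identity on $\partial T$. Then $X$ and $X'$ are homeomorphic after $2(k+m)$ blow-ups.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Lemma~\ref{lem:cs}, the manifolds $X\cs(m_0+2)\CPb$ and $X'\cs(m_0+2)\CPb$ are joined by a smooth $s$-cobordism whose side boundary is the mapping cylinder of $h|_{\partial X}$. Apply Theorem~\ref{thm:scob}, and absorb the $m_0+2$ blow-ups into $T$.

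(2) Every homology $3$-sphere bounds a contractible topological $4$-manifold \cite{Fre}. Cap off the components of $\partial T$ in this way. The result is a closed simply connected topological manifold $\widehat T$ with form $\langle-1\rangle^{k+m}$. The diffeomorphism extends by the identity to a homeomorphism $X\cs\widehat T\to X'\cs\widehat T$. Add a second copy of $\widehat T$ to both sides. Since $\KS(\widehat T\cs\widehat T)=0$, the manifold $\widehat T\cs\widehat T$ is homeomorphic to $2(k+m)\CPb$.
\end{proof}

The following consequence applies in particular to the corks of \cite{ADMT}.

\begin{corollary}\label{cor:cork}
Let $C$ be a contractible $4$-manifold, and let $\tau$ be an orientation-preserving diffeomorphism of $\partial C$. For some $T=T(N,k,m)$, the map $\tau$ extends to a diffeomorphism of $C\cs T$ which is the identity on $\partial T$.
\end{corollary}

\begin{proof}
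The map $\tau$ extends to a homeomorphism of $C$ \cite{Fre,FQ}, so Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{The size of the summand}\label{subsec:size}
The examples in \cite{FM} show that blow-ups alone do not suffice in Theorem~\ref{thm:main}. For the Whitney trick we can say more, using two invariants of an oriented homology $3$-sphere $Y$.

The first is the invariant $r_0(Y)\in(0,\infty]$ of Nozaki--Sato--Taniguchi \cite[Theorem~1.1, Corollary~1.4]{NST}. If a simply connected negative definite $4$-manifold has boundary $Y_1\sqcup-Y_2$, then $r_0(Y_2)\leq r_0(Y_1)$. In addition,
\[
r_0(Y_1\cs Y_2)\geq\min\{r_0(Y_1),r_0(Y_2)\},\qquad r_0(-\Sigma(p,q,pq-1))=\frac1{4pq(pq-1)},
\]
and $r_0(S^3)=\infty$.

The second is the correction term $d(Y)$ of Ozsv\'ath--Szab\'o \cite{OS1}. It is additive, changes sign with the orientation, and is nonnegative if $Y$ bounds a negative definite $4$-manifold. For an alternating knot $K$ with signature $\operatorname{sign}K$, the $(+1)$-surgery satisfies \cite[Corollary~1.5]{OS2}
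\begin{equation}\label{eq:d}
d(S^3_1(K))=2\min\bigl\{0,\,-\lceil-\operatorname{sign}K/4\rceil\bigr\}.
\end{equation}

For $g\geq1$, let $K_g$ be the right-handed $(2,2g+1)$ torus knot and let $V_g$ be its $(+1)$-trace. The proof of Corollary~\ref{cor:sphere} reduces the embedding of a generator of $H_2(V_g)$ to a Whitney problem.

\begin{theorem}\label{thm:size}
Let $T$ be a simply connected negative definite $4$-manifold whose boundary consists of homology spheres $Y_1,\dots,Y_l$. If a generator of $H_2(V_g)$ is represented by a smoothly embedded sphere in $V_g\cs T$, then
\[
\min_j r_0(-Y_j)\leq\frac1{8(2g+1)(4g+1)}\qquad\text{and}\qquad\sum_j d(Y_j)\geq g.
\]
Consequently, connected sums of the members of a fixed finite family of such manifolds cannot solve all Whitney problems. Neither $N$ nor $k$ can be bounded in Theorem~\ref{thm:whitney}.
\end{theorem}

\begin{proof}
The sphere has square $+1$, so it splits off a $\CP$ summand. Removing this summand leaves a simply connected negative definite manifold with boundary $S^3_1(K_g)\sqcup\partial T$. Join the components of $\partial T$ by deleting arcs, or delete a ball if $l=0$. The boundary becomes
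\[
-\Sigma(2,2g+1,4g+1)\sqcup Y,\qquad Y=Y_1\cs\cdots\cs Y_l.
\]
It follows that $\min_jr_0(-Y_j)\leq r_0(-Y)\leq r_0(-\Sigma(2,2g+1,4g+1))$, which is the first inequality. Deleting one more arc gives $d(S^3_1(K_g))+d(Y)\geq0$. Since $\operatorname{sign}K_g=-2g$, equation \eqref{eq:d} gives $d(Y)\geq2\lceil g/2\rceil\geq g$.

For sums of the members of a finite family, $\min_j r_0(-Y_j)$ is bounded below by a positive constant. So the first inequality fails for large $g$, and in particular $N$ cannot be bounded. Finally, $d(\partial T_N)=-d(S^3_1(J_N))\leq2$ by Remark~\ref{rem:J} and \eqref{eq:d}. Hence $T=T(N,k,m)$ requires $k\geq g/2$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:size} concerns Whitney disks. We do not know whether the conclusion of Theorem~\ref{thm:main} can always be reached with a fixed value of $N$.
\end{remark}

\section{The trace of the Borromean rings}\label{sec:borromean}

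In this section we allow the summand to have a degenerate intersection form, and we show that a single manifold then suffices. Let $Q$ be obtained from $B^4$ by attaching $0$-framed $2$-handles along the three components of the Borromean rings. It is simply connected and spin, its intersection form is zero, and its boundary is the $3$-torus. The role of $Q$ is to remove genus.

\begin{lemma}\label{lem:genus}
Let $\Sigma\subset E$ be a disjoint union of embedded framed surfaces of total genus $k$, each connected with one boundary circle. Suppose that every loop in $\Sigma$ is null-homotopic in $E$. Then the framed link $\partial\Sigma$ bounds disjoint embedded framed disks in $E\cs kQ$.
\end{lemma}

\begin{proof}
Choose $k$ disjoint once-punctured tori in the interior of $\Sigma$ whose complement is planar. Let $\Theta_0$ be one of them. The framing identifies its tubular neighborhood with
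\[
U=\Theta_0\times D^2\cong(S^1\times B^3)\mathbin{\natural}(S^1\times B^3).
\]
The rest of $\Sigma$ meets $\partial U$ in the framed knot $\beta=\partial\Theta_0\times\{0\}$. Delete the interior of $U$ from $E$, and attach a $2$-handle to the new boundary component along $\beta$. Replace $\Theta_0$ by the core of this handle. Doing this for all $k$ punctured tori turns $\Sigma$ into disjoint embedded framed disks. It remains to identify the new ambient manifold.

Each $U$ is a regular neighborhood of a null-homotopic wedge of two circles. Homotopic embeddings of graphs in a $4$-manifold are isotopic, so there is an ambient isotopy of $E$, fixed near $\partial E$, which moves the $k$ neighborhoods into disjoint balls. Each modification is therefore a connected sum with the manifold obtained by the same modification from an orientation-preserving embedding $U\to S^4$.

Up to isotopy, such an embedding is determined by the framings of the two $1$-handles, which give two elements of $\pi_1(SO(3))=\Z/2$. These elements can be changed arbitrarily by precomposing with the diffeomorphisms
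\[
(p,z)\longmapsto(p,f(p)z),\qquad f\colon\Theta_0\to S^1,\quad f=1\text{ near }\partial\Theta_0,
\]
and these preserve the framed knot $\beta$. So we may use the embedding given by the Kirby diagram in Remark~\ref{rem:J}. There $U$ is described by two dotted components of the Borromean rings, and $\beta$ is the third component with framing zero. The complement of $U$ in $S^4$ is described by the mirror diagram with the dots replaced by $0$-framings. Attaching the handle along $\beta$ gives the $0$-trace of the mirror image of the Borromean rings. This link is amphichiral, so the result is $Q$.
\end{proof}

\begin{lemma}\label{lem:solveQ}
Let $(E,\gamma)$ be a Whitney problem in which each $\gamma_i$ bounds an immersed disk with even Euler number. Then it has a solution in $E\cs kQ$ for some $k$.
\end{lemma}

\begin{proof}
Choose such disks $W_i$, meeting a collar of $\partial E$ in a product, and add kinks to make them framed. For each double point, select one of its two sheets, say in $W_i$, and a parallel copy of $\Theta_i$ in the collar. The copies may be taken pairwise disjoint. They have trivial normal bundles, and each meets $\bigcup W_j$ in one point.

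Join each double point, within its selected sheet, to the intersection point with its torus. Choose these arcs to be disjoint and to avoid the other double points and tori. Remove each double point by tubing its other sheet to the torus along the arc \cite{Nor}, \cite[Section~1.8]{FQ}. The result is a disjoint union of embedded framed surfaces bounded by $\gamma$. Each is a connected sum of a disk with copies of the tori $\Theta_i$, so all of its loops are null-homotopic in $E$. Now apply Lemma~\ref{lem:genus}.
\end{proof}

\begin{theorem}\label{thm:scobQ}
Let $Z$ be a smooth $5$-dimensional $s$-cobordism from $X$ to $X'$. For a suitable tube and some $k$, the cobordism $Z\cs_I kQ$ is diffeomorphic to $(X\cs kQ)\times I$, relative to $X\cs kQ$ and to the side boundary.
\end{theorem}

\begin{proof}
Arrange $F=A\cup A'$ as in Lemma~\ref{lem:middle}. Since $F$ is $\pi_1$-negligible, the Whitney circles bound immersed Whitney disks whose interiors miss $F$. For the same reason, each sphere of $F$ has an immersed dual sphere, which meets it once and is otherwise disjoint from $F$. We claim that the Whitney disks may be chosen with even Euler numbers.

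Suppose that a Whitney disk $W$ has odd Euler number, and that one of its boundary arcs lies on $A_i$. A boundary twist along this arc \cite[Section~1.3]{FQ} makes $e(W)$ even, and creates one intersection of the interior of $W$ with $A_i$. Tube $W$ to a parallel copy of $A_i'$. This does not change $e(W)$. By \eqref{eq:lambda}, the interior of $W$ now meets each sphere of $F$ in an even number of points. Remove these points by tubing $W$ into copies of the dual spheres. Each dual sphere is used an even number of times, so $e(W)$ stays even. This proves the claim.

Use the collars of these disks to define the Whitney problem in the exterior of $F$. By Lemma~\ref{lem:solveQ} it has a solution after summing with $kQ$. The handles then cancel as in the proof of Theorem~\ref{thm:scob}.
\end{proof}

The Casson--Sullivan invariant vanishes automatically when $H_1(X;\Z/2)=0$. We therefore obtain Wall's theorem with $Q$ in place of $S^2\times S^2$.

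\begin{corollary}
If $X$ and $X'$ are homeomorphic smooth $4$-manifolds with $H_1(X;\Z/2)=0$, then $X\cs kQ$ and $X'\cs kQ$ are diffeomorphic for some $k$.
\end{corollary}

\end{document}
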